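\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,braket,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\dd}{\mathsf d}
\newcommand{\ii}{\mathrm i}
\newcommand{\pauli}{\mathsf P}
\newcommand{\zak}{\mathcal Z}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Disentangling Clifford quantum cellular automata]
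{Disentangling Clifford quantum cellular automata:\\ Local generation with clean ancillas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Clifford quantum cellular automaton (QCA) is a locality-preserving automorphism of a spin system that sends Pauli operators to Pauli operators.
In three dimensions some of them are not circuits, and the states they prepare, such as the three-fermion Walker--Wang state, have had no known disentangler other than a nontrivial QCA.
We prove that every translation invariant Clifford QCA over prime qudits, in every spatial dimension~$\dd$, is implemented exactly by a constant-time Hamiltonian evolution, using finite dimensional ancillas that begin and end in a product state.
The interactions decay as a stretched exponential.
In particular, all these QCA prepare states in the trivial phase.
More generally, consider translation invariant Pauli stabilizer Hamiltonians, over qudits of any dimensions, that have a unique ground state on large tori.
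Their ground states are all trivial unless $4$ divides~$\dd$, and in that case they represent at most one nontrivial phase.
The proof lifts the stabilizer group to an integral symplectic lattice, prepares the state on harmonic oscillators, and removes the oscillators by a rigidity theorem for product states that is uniform in the local dimension.
\end{abstract}

\maketitle

\section{Introduction}

One can ask for topological phases of states, and one can ask for topological phases of dynamics.
In the first problem, two states are identified if a short Hamiltonian evolution takes one to the other.
In the second, one studies automorphisms of the observable algebra that move each operator by a bounded distance, called \emph{quantum cellular automata} (QCA), and discards those that are shallow circuits or shifts.
The two problems are linked.
A QCA applied to a product state gives an invertible state, so there is a homomorphism
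\begin{equation}
\{\text{QCA}\}\big/\{\text{circuits and shifts}\}
\longrightarrow
\{\text{invertible states}\}\big/\{\text{Hamiltonian evolutions}\}.
\label{eq:map}
\end{equation}

The left-hand side vanishes in one and two dimensions~\cite{GNVW,FH}.
The first candidate for a nonzero element was a three-dimensional QCA~\cite{HFH} that prepares the three-fermion Walker--Wang state~\cite{BCFV}.
It is a Clifford QCA, and further examples followed~\cite{Haah3D,Shirley}.
Haah~\cite{Haah} computed the group $\mathfrak C(\dd,p)$ of translation invariant Clifford QCA over $p$-dimensional qudits, modulo Clifford circuits and shifts, for all dimensions~$\dd$ and primes~$p$.
Whenever it is nonzero, it is the quadratic Witt group~$W(\FF_p)$.
Recently, Yang~\cite{Yang} for odd~$p$, and Kwan, Long, and Haah~\cite{KLH} for the three-fermion QCA, proved that three-dimensional examples stay nontrivial when arbitrary gates are allowed.

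The image of these classes under~\eqref{eq:map} has not been determined.
The cobordism conjecture~\cite{Kapustin,FreedHopkins} predicts that three-dimensional spin systems have no nontrivial invertible phase.
However, as pointed out in the introduction of~\cite{Haah}, no Hamiltonian evolution was known to disentangle the three-fermion state, not even by an existence proof.
The question is raised again in~\cite{KLH}.
There are three related results.
Fidkowski and Hastings~\cite{Pump} connect the three-fermion QCA to a quasi-local pump of fermionic $p+\ii p$ layers.
Qubit Clifford QCA in dimensions $4k+1$ are written as non-Clifford circuits in~\cite{EverySPT}.
With infinite dimensional sites, Jones, Sopenko, and Thorngren~\cite{JST} identify the classification of QCA with that of invertible states, which leaves open the value of a given class.

We settle the question for all of Haah's groups.
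Let us first be precise about locality and ancillas.
We call an automorphism {\bf locally generated} if it is the evolution over $0\le t\le1$ by a Hamiltonian $H(t)=\sum_X h_X(t)$, with terms continuous in~$t$ and supported on finite sets $X\subset\ZZ^\dd$, such that
\begin{equation}
\sup_{t,x}\ \sum_{X\ni x}\|h_X(t)\|\,e^{(\diam X)^a}<\infty
\qquad\text{for some }a>0. \label{eq:decay}
\end{equation}
Such evolutions exist by Lieb--Robinson bounds~\cite{NSY}, and they form a group that contains all circuits.
Ancillas are finite dimensional, with the same dimension at every site.
Two states are {\bf in the same phase} if a locally generated automorphism relates them after each is tensored with a pure product state of ancillas.
A state is {\bf trivial} if it is in the phase of a pure product state.
We write $\alpha_*\xi=\xi\circ\alpha^{-1}$ for the action of an automorphism on a state.

\begin{theorem}\label{thm:main}
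Let $\alpha$ be a translation invariant Clifford QCA over prime qudits on~$\ZZ^\dd$, where $\dd\ge1$.
There are ancillas, a pure product state~$o$ of the ancillas, and a locally generated automorphism~$\beta$ of the enlarged system such that
\begin{equation}
\beta_*(\xi\otimes o)=\alpha_*\xi\otimes o\qquad\text{for every state }\xi.\label{eq:clean}
\end{equation}
In particular, $\alpha$ maps every pure product state to a trivial state.
\end{theorem}

We say that $\alpha$ is {\bf generated with clean ancillas} if~\eqref{eq:clean} holds.
Theorem~\ref{thm:main} will follow from a statement about states, in which the qudit dimensions are arbitrary and no QCA is assumed to exist.
An {\bf invertible stabilizer state} is the infinite volume ground state of a translation invariant Pauli stabilizer Hamiltonian that has a unique ground state on every large torus; see~\ref{def:inv}.

\begin{theorem}\label{thm:states}
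An invertible stabilizer state on~$\ZZ^\dd$ is trivial if $\dd\neq0\bmod4$, or if all its qudits have odd dimension.
If $\dd=0\bmod4$, the nontrivial ones, if any, are all in one phase, and the tensor product of two of them is trivial.
\end{theorem}

\begin{table}[t]
\begin{tabular}{l||c|c|c|c}
\hline\hline
$\dd\bmod4$ \quad ($\dd\ge3$) & $0$ & $1$ & $2$ & $3$\\
\hline
$\mathfrak C(\dd,2)$, from~\cite{Haah} & $0$ & $\ZZ_2$ & $0$ & $\ZZ_2$\\
$\mathfrak C(\dd,p)$ for odd $p$, from~\cite{Haah} & $0$ & $0$ & $0$ & $W(\FF_p)$\\
\hline
Prime Clifford QCA with clean ancillas & $0$ & $0$ & $0$ & $0$\\
Phases of invertible stabilizer states & $0$ or $\ZZ_2$ & $0$ & $0$ & $0$\\
\hline\hline
\end{tabular}
\vspace{2ex}
\caption{The upper rows are taken modulo Clifford circuits and shifts.
The lower rows, proved here, are taken modulo locally generated automorphisms.}
\label{tb:result}
\end{table}

The results are collected in Table~\ref{tb:result}.
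Since every translation invariant Clifford QCA over prime qudits lies in the kernel of~\eqref{eq:map}, the nontriviality theorems of~\cite{Yang,KLH} give

\begin{corollary}
For $\dd=3$, the kernel of~\eqref{eq:map} is not finitely generated, and the three-fermion QCA is a nonzero element of it.
\end{corollary}

Theorem~\ref{thm:states} also applies to non-Clifford QCA.
By~\ref{lem:clean}, any three-dimensional QCA that prepares an invertible stabilizer state from a product state is generated with clean ancillas.
The possible exception in dimensions divisible by~$4$ is consistent with the cobordism conjecture, which predicts the phase~$w_2w_3$ in $\dd=4$; see~\cite{ChenHsin} for a lattice model.

Two questions remain open here.
We do not prove that the exceptional phase is nontrivial.
We also do not decide whether $\alpha\otimes\mathrm{id}$ is locally generated up to shifts, which would require the correct action on \emph{every} state of the ancillas.
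In addition, our Hamiltonians are neither of finite range nor translation invariant.

The idea of the proof is to change the coefficients from~$\FF_p$ to~$\RR$.
Following Gottesman, Kitaev, and Preskill~\cite{GKP}, a stabilizer group is a lattice in the phase space of harmonic oscillators.
For an invertible state this lattice is a unimodular symplectic module over~$\ZZ[\ZZ^\dd]$.
The Laurent extension theorem of algebraic $L$-theory, used over~$\FF_p$ in~\cite{Haah}, shows over~$\ZZ$ that the module is standard, apart from one Arf invariant.
(Geiko and Shuklin~\cite{GS} have used relative $L$-groups to classify invertible stabilizer codes under a different, algebraic equivalence.)
The state is therefore prepared by a QCA that acts linearly on oscillators.
This QCA need not be a circuit, but its tensor product with its inverse is one, and the inverse can be applied to the oscillator vacuum.
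The by-product is then a Gaussian state, which three quasi-local shears disentangle.

Truncating the oscillators and the shears gives a finite dimensional circuit that is only approximately correct.
The last ingredient repairs the error exactly.
We show that a pure state with finite correlation range is trivial as soon as it is locally close to a product state, with a threshold that depends only on~$\dd$.
The proof is a quadratically convergent iteration, in the spirit of the stability proof in~\cite{BHM}, but it involves no Hamiltonian or spectral gap.

The paper is arranged as follows.
In~\S\ref{sec:lattice} we attach a lattice to an invertible stabilizer state, and in~\S\ref{sec:witt} we bring it to standard form.
In~\S\ref{sec:osc} we construct the oscillator circuits.
In~\S\ref{sec:rigid}, which is independent of the earlier sections, we prove the rigidity theorem.
In~\S\ref{sec:finite} we return to finite dimensions and prove Theorems~\ref{thm:main} and~\ref{thm:states}.

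{\bf Conventions.}
Distances are in the $\ell^\infty$ metric, and $B_r(x)$ is the ball of radius~$r$ around~$x$.
A circuit is a finite sequence of layers, each consisting of unitary gates with disjoint supports of bounded diameter.
Its {\bf spread} is the sum, over the layers, of the largest diameter of a gate.
A state~$\varphi$ has {\bf range}~$\ell$ if $\varphi(ab)=\varphi(a)\varphi(b)$ whenever the supports of $a$ and $b$ are more than~$\ell$ apart.
To {\bf block} is to regard cubes of a fixed side as new sites; this does not affect the notions above.
A torus is $T=(\ZZ/n\ZZ)^\dd$.
We put $A=\ZZ[x_1^{\pm1},\ldots,x_\dd^{\pm1}]$ and $A_\RR=A\otimes\RR$, with the involution $x_i\mapsto x_i^{-1}$.
The dagger of a matrix over these rings is its transpose with the involution applied.

\section{Stabilizer states and symplectic lattices}\label{sec:lattice}

Let each site carry $q$ qudits of dimensions $N_1,\ldots,N_q\ge1$.
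Qudits of dimension one are allowed; they will be useful for stabilization.
An element $(a,b)\in A_\RR^q\oplus A_\RR^q$ is a finitely supported assignment of a point of~$\RR^2$ to each qudit.
Define
\begin{equation}
\lambda\big((a,b),(a',b')\big)=b^\dag a'-a^\dag b'\in A_\RR,
\end{equation}
and let $\omega$ be the constant term of~$\lambda$.
The other coefficients of~$\lambda(u,v)$ are the values of~$\omega$ on translates of~$u$ and~$v$.
We use three $A$-modules $P^*\subseteq\Lambda_0\subseteq P$:
\begin{equation}
P=\{a_j,b_j\in N_j^{-1/2}A\},\qquad
P^*=\{a_j,b_j\in N_j^{1/2}A\},\qquad
\Lambda_0=\{a_j\in N_j^{1/2}A,\ b_j\in N_j^{-1/2}A\}.
\end{equation}
On one qudit of dimension~$N$, let $X\ket j=\ket{j+1}$ and $Z\ket j=e^{2\pi\ii j/N}\ket j$.
For $v=(k,l)/\sqrt N$ put $\pauli(v)=e^{-\pi\ii kl/N}Z^lX^k$.
Taking tensor products defines a Pauli operator~$\pauli(v)$ for all $v\in P$, and
\begin{equation}
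\pauli(u)\pauli(v)=e^{\pi\ii\,\omega(u,v)}\pauli(u+v).
\end{equation}
The operator $\pauli(v)$ is a scalar exactly when $v\in P^*$.
The module $\Lambda_0$ corresponds to the stabilizers of the product state~$\ket0$.

\begin{definition}\label{def:inv}
An {\bf invertible stabilizer Hamiltonian} is a finite list of operators~$h_i$, each a phase times some~$\pauli(v_i)$, with the following property.
All translates of the~$h_i$ commute, and on every sufficiently large torus~$T$ their common $+1$ eigenspace is spanned by a single unit vector~$\psi_T$.
Its {\bf lattice} is the $A$-module $\Lambda=P^*+\sum_iAv_i$.
\end{definition}

For example, a translation invariant Clifford QCA descends to every large torus, so the images of the single-qudit operators~$Z$ form an invertible stabilizer Hamiltonian.
Commutativity says that $\lambda(\Lambda,\Lambda)\subseteq A$.
Also $\Lambda\otimes\RR=A_\RR^{2q}$, because $P/P^*$ has finite exponent.

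\begin{lemma}\label{lem:unimodular}
The module $\Lambda$ is free of rank~$2q$, and every $A$-linear map $\Lambda\to A$ is $\lambda(v,\cdot)$ for a unique $v\in\Lambda$.
Consequently, if $v\in P$ and $\omega(v,\Lambda)\subseteq\ZZ$, then $v\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda_T$ and $P_T^*$ be the images of $\Lambda$ and $P^*$ in $\RR^{2q|T|}$ for a large torus~$T$, and let $D=\prod_jN_j$.
The stabilizer group on~$T$ fixes a one-dimensional space, so its order $[\Lambda_T:P_T^*]$ is $D^{|T|}$.
This is also the covolume of~$P_T^*$.
Hence $\Lambda_T$ has covolume one, and the integral form $\omega$ is perfect on it.

Let $\mm$ be a maximal ideal of~$A$.
The field $A/\mm$ is finite, say of characteristic~$p$.
Choose the side~$n$ of~$T$ to be large, prime to~$p$, and divisible by $|(A/\mm)^\times|$.
Then $\mm$ contains the ideal $J=(p,x_1^n-1,\ldots,x_\dd^n-1)$.
Let $\widehat\ZZ_p$ denote the $p$-adic integers.
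The ring $\widehat\ZZ_p[T]$ is a product of discrete valuation rings, and $\Lambda_T\otimes\QQ\cong\QQ[T]^{2q}$.
So $\Lambda_T\otimes\widehat\ZZ_p$ is free of rank~$2q$ over $\widehat\ZZ_p[T]$.
A $\widehat\ZZ_p[T]$-linear functional is determined by its constant term, and $\omega$ is perfect, so every such functional has the form $\lambda(v,\cdot)$.
Approximating a basis and its dual basis modulo~$p$, we find $u_j,w_i\in\Lambda$, for $1\le i,j\le2q$, with
\begin{equation}
\lambda(w_i,u_j)=\delta_{ij}\bmod J.
\end{equation}
Thus the composition $A_\mm^{2q}\to\Lambda_\mm\to A_\mm^{2q}$ given by the $u_j$ and the $\lambda(w_i,\cdot)$ is invertible.
The kernel of the second map is torsion-free of rank zero, so it vanishes.
Therefore $\Lambda_\mm$ is free, and the $\lambda(w_i,\cdot)$ generate $\Hom_A(\Lambda,A)_\mm$.

Since $\mm$ was arbitrary, $\Lambda$ is projective and every functional is of the stated form.
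Finitely generated projective $A$-modules are free~\cite{Swan}.
Uniqueness and the last claim follow because $\lambda$ is nondegenerate on $A_\RR^{2q}$.
\end{proof}

\begin{lemma}\label{lem:state}
For each finite region, the restriction of~$\psi_T$ is independent of~$T$ once $T$ is large.
The limit~$\psi$ is a translation invariant pure state of finite range.
\end{lemma}

\begin{proof}
If $v\in\Lambda$, then $\pauli(v)$ is a fixed phase times a finite product of translates of the~$h_i^{\pm1}$.
So $\pauli(v)\psi_T=\chi(v)\psi_T$ for large~$T$, where the phase $\chi(v)$ is independent of~$T$ and invariant under translations.
If $v\in P\setminus\Lambda$, then by~\ref{lem:unimodular} some stabilizer fails to commute with~$\pauli(v)$, and the expectation of~$\pauli(v)$ is zero.
The same reasoning shows that $\psi$ is the only state in which all translates of the~$h_i$ equal~$1$.
Such states form a face of the state space, so $\psi$ is pure.

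Let $\ell$ bound the diameters of the~$v_i$, and let $u,v\in P$ have supports more than~$\ell$ apart.
No translate of a~$v_i$ meets both supports.
Hence $u+v\in\Lambda$ implies $u,v\in\Lambda$, by~\ref{lem:unimodular}.
It follows that $\psi(\pauli(u)\pauli(v))=\psi(\pauli(u))\psi(\pauli(v))$ in all cases.
\end{proof}

These limits~$\psi$ are the invertible stabilizer states.
Their class is closed under blocking and under tensor products, and a tensor product has the direct sum of the two lattices as its lattice.

\section{Witt classes and coarse graining}\label{sec:witt}

Let $B$ be one of the rings $\ZZ,\RR,\FF_2$.
A {\bf quadratic form} over $B[\ZZ^\dd]$ is a square matrix~$\phi$ with $\phi-\phi^\dag$ invertible, taken up to adding matrices $\theta+\theta^\dag$.
We say that $\phi$ {\bf refines} $\phi-\phi^\dag$.
Modulo congruence and direct sums with the {\bf hyperbolic} form $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, these forms make up the Witt group $L_2(B[\ZZ^\dd])$, written $\widetilde{\mathfrak W}^-$ in~\cite{Haah}.
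It is one of the four quadratic $L$-groups $L_m$, $m\in\ZZ/4\ZZ$.
Finitely generated projective modules over our rings are free, so the free and projective $L$-groups agree.
We use the following classical results.

\begin{theorem}[\cite{Shaneson,Ranicki}; {\cite[\S13A]{Wall}}]\label{thm:split}
There is an isomorphism, natural in~$B$,
\begin{equation}
L_2(B[\ZZ^\dd])\cong\bigoplus_{I\subseteq\{1,\ldots,\dd\}}L_{2-|I|}(B).
\end{equation}
The summand labelled by~$I$ is contained in the image of the split injection $L_2(B[\ZZ^I])\to L_2(B[\ZZ^\dd])$.
Moreover, $L_m(\ZZ)=\ZZ,\,0,\,\ZZ/2\ZZ,\,0$ for $m=0,1,2,3$, and the maps $L_0(\ZZ)\to L_0(\RR)$ and $L_2(\ZZ)\to L_2(\FF_2)$ are injective.
\end{theorem}

\begin{lemma}\label{lem:class}
The form $\lambda$ on~$\Lambda$ has a quadratic refinement.
The class of any refinement is a sum $\sum_Iy_I$ over the subsets with $|I|=0\bmod4$, and $2y_I=0$.
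If all $N_j$ are odd, some refinement has class zero.
\end{lemma}

\begin{proof}
By~\ref{lem:unimodular}, the Gram matrix of~$\lambda$ in a basis of~$\Lambda$ is invertible and antihermitian.
Its diagonal entries have zero constant term, so it can be written as $\phi-\phi^\dag$.
Over~$\RR$ a refinement is unique, and $\Lambda\otimes\RR=A_\RR^{2q}$ is hyperbolic.
By~\ref{thm:split}, the components with $|I|=2\bmod4$ vanish.
Those with odd $|I|$ lie in zero groups.

Suppose that all $N_j$ are odd.
Then $P^*/2P^*\to\Lambda/2\Lambda$ is an isomorphism, and the Gram matrix of~$P^*$ is standard modulo~$2$.
So $\Lambda/2\Lambda$ has a hyperbolic refinement~$\phi'$.
The difference $\phi'-\phi$ is hermitian modulo~$2$, hence equals $\theta+\theta^\dag+\Delta$ for a diagonal matrix~$\Delta$ with entries $0$ or~$1$.
Now $\phi+\Delta$ is another refinement over~$\ZZ$, and it is hyperbolic modulo~$2$.
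By~\ref{thm:split}, its remaining components vanish.
\end{proof}

The {\bf top Arf invariant} of a refinement is its component $y_{\{1,\ldots,\dd\}}$.
It is zero unless $\dd=0\bmod4$, and it is additive under direct sums.

\begin{proposition}\label{prop:S}
Suppose that some refinement of~$\Lambda$ has zero top Arf invariant.
After blocking into cubes of side~$2$ and adding qudits of dimension one, there is an invertible matrix~$S$ over~$A_\RR$ that preserves~$\lambda$ and satisfies $S\Lambda_0=\Lambda$.
\end{proposition}

\begin{proof}
Blocking by~$2$ along the $j$-th axis restricts scalars to the subring in which $x_j$ has even exponents, and retains the part of a form that lies in that subring.
This induces a homomorphism of Witt groups, and the homomorphisms for different axes commute.
A form that does not involve~$x_j$ is sent to the direct sum of two copies of itself.
Each nonzero $y_I$ in~\ref{lem:class} omits some index~$j$ and has order~$2$, so blocking along all axes kills it.

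Therefore the blocked lattice becomes hyperbolic after hyperbolic planes are added.
Adding a hyperbolic plane is the same as adding a qudit of dimension one.
The enlarged lattice~$\Lambda$ then has a basis whose Gram matrix equals that of the standard basis of~$\Lambda_0$, which consists of the vectors $(N_j^{1/2},0)$ and $(0,N_j^{-1/2})$.
Both are bases of $A_\RR^{2q}$ over~$A_\RR$.
Let $S$ map the standard basis to the new one.
\end{proof}

\section{Circuits on oscillators}\label{sec:osc}

In this section a site may have a separable infinite dimensional Hilbert space.
All circuits are periodic.
We compute on tori whose side is a large multiple of the period, and all gates and constants are independent of the torus.
Overall phases are ignored.

On $L^2(\RR^m)$, define the Weyl operators by $(W(a,b)g)(y)=e^{-\pi\ii a\cdot b}e^{2\pi\ii b\cdot y}g(y-a)$.
They satisfy $W(u)W(v)=e^{\pi\ii\,\omega(u,v)}W(u+v)$.
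For each real symplectic matrix~$G$ there is a unitary~$\hat G$, unique up to a phase, with $\hat GW(v)\hat G^{-1}=W(Gv)$.
It preserves Schwartz functions and extends to tempered distributions~\cite[Ch.~4]{Folland}.
A {\bf Gaussian automaton} is an invertible matrix~$G$ over~$A_\RR$ that preserves~$\lambda$.
It gives a symplectic matrix, and hence a unitary~$\hat G$, on every torus.
We write $\vac$ for the normalized product wave function $e^{-\pi y\cdot y}$.

\begin{lemma}[cf.~\cite{ANW}]\label{lem:swap}
For a Gaussian automaton~$G$, the unitary $\hat G\otimes\hat G^{-1}$ is a circuit.
Likewise, $\alpha\otimes\alpha^{-1}$ is a circuit for any QCA~$\alpha$.
\end{lemma}

\begin{proof}
Let $s_x$ exchange the two copies at the site~$x$, and let $\hat G_1=\hat G\otimes I$.
Then
\begin{equation}
\hat G\otimes\hat G^{-1}=\Big(\prod_x\hat G_1s_x\hat G_1^{-1}\Big)\prod_xs_x .
\end{equation}
The factors in parentheses commute.
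The one labelled by~$x$ implements a symplectic matrix that differs from the identity only within a fixed distance of~$x$, so it is a local gate.
Commuting gates of bounded diameter can be arranged in finitely many layers.
For a QCA, use the gates $(\alpha\otimes\mathrm{id})(s_x)$.
\end{proof}

\subsection{Qudits inside oscillators}

For a qudit of dimension~$N$, the ideal encoding of~\cite{GKP} is the map into tempered distributions
\begin{equation}
\Theta\ket j=\sum_{k\in\ZZ}\delta\big(y-y_{j,k}\big),\qquad y_{j,k}=(j+Nk)/\sqrt N .
\end{equation}
We use the same letter for its tensor products.
Directly from the definitions,
\begin{equation}
W(v)\Theta=\Theta\,\pauli(v)\qquad(v\in P).\label{eq:intertwine}
\end{equation}
On a torus, any distribution fixed by the Weyl operators of the standard basis of~$\Lambda_0$ is a multiple of~$\Theta\ket0$.
Indeed, invariance under the modulations forces it to be a sum of point masses on the support of~$\Theta\ket0$, and invariance under the translations makes the masses equal.

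Let $Q\subset\RR^2$ be the open square of side $N^{-1/2}$ centered at the origin.
For $f\in L^2(Q)$, put
\begin{equation}
\zak(\ket j\otimes f)=N^{1/4}\int f(v)\,W(v)\Theta\ket j\,\mathrm dv .\label{eq:zak}
\end{equation}
This is a form of the Zak transform~\cite{Zak}.
At the point $y_{j,k}+a$, with $|a|<\frac12N^{-1/2}$, its value is
\[
N^{1/4}\int f(a,b)\,e^{\pi\ii ab+2\pi\ii b\,y_{j,k}}\,\mathrm db .
\]
By Parseval's identity in~$k$, the map $\zak:\CC^N\otimes L^2(Q)\to L^2(\RR)$ is an isometry.
Restrict it to functions supported on $\frac12Q$.
The orthogonal complements of the domain in $\CC^N\otimes L^2(\RR^2)$ and of the image in $L^2(\RR)$ are now both infinite dimensional.
We can therefore extend the restriction to a unitary $\CC^N\otimes L^2(\RR^2)\to L^2(\RR)$, which we also call~$\zak$.
Its tensor product over all qudits is an on-site unitary.
Formula~\eqref{eq:zak} continues to hold, with the product of the constants, for any state of the qudits and any wave function supported on the product of the squares~$\frac12Q$.
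We call such a wave function {\bf narrow}.

\begin{proposition}\label{prop:exact}
Let $\psi$ be an invertible stabilizer state whose lattice is $S\Lambda_0$, with $S$ as in~\ref{prop:S}.
There are a unit vector $f\in L^2(\RR^{2q})$, a Gaussian automaton~$G$ on $3q$ further oscillators per site, and a circuit that maps
\begin{equation}
\ket0\otimes f^{\otimes T}\otimes\vac\ \longmapsto\ \psi_T\otimes f^{\otimes T}\otimes\hat G\,\vac .
\end{equation}
\end{proposition}

\begin{proof}
Let $e_i$ run over the translates of the standard basis of~$\Lambda_0$.
By~\eqref{eq:intertwine}, $\Theta\psi_T$ is an eigenvector of $W(Se_i)$ with eigenvalue $\chi(Se_i)$, which is invariant under translations.
Choose a translation invariant real vector~$\eta$, with on-site value independent of~$T$, such that
\[
e^{2\pi\ii\,\omega(Se_i,\eta)}=\chi(Se_i)\qquad\text{for all }i .
\]
One can take $\eta=S\eta_0$, where $\eta_0$ solves the on-site equations $e^{2\pi\ii\,\omega(e_i,\eta_0)}=\chi(Se_i)$.
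Then $\hat S^{-1}W(-\eta)\Theta\psi_T$ is fixed by every $W(e_i)$.
Hence $W(\eta)\hat S\,\Theta\ket0=c\,\Theta\psi_T$ for a constant~$c$.

The norm of~$S$ on $\ell^\infty$ is bounded independently of~$T$.
So we can choose a smooth~$f$ with such a small support that $F=f^{\otimes T}$ and $F\circ S^{-1}$ are both narrow.
Using $W(\eta)\hat SW(v)=e^{2\pi\ii\,\omega(\eta,Sv)}W(Sv)W(\eta)\hat S$ in~\eqref{eq:zak}, and $\det S=1$ on the torus, we get
\begin{equation}
\zak^{-1}\,W(\eta)\,\hat S\,\zak\,(\ket0\otimes F)=c\;\psi_T\otimes\big(e^{2\pi\ii\,\omega(\eta,\cdot)}\,F\circ S^{-1}\big).\label{eq:key}
\end{equation}
Comparing norms gives $|c|=1$.

The phase $e^{2\pi\ii\,\omega(\eta,\cdot)}$ is removed by on-site multiplications.
The unitary $\hat R:F'\mapsto F'\circ S$ then restores~$F$.
It belongs to the Gaussian automaton $R=\diag(S^{-1},S^\dag)$ on $2q$ oscillators per site.
We have thus mapped $\ket0\otimes F$ to $\psi_T\otimes F$ by on-site unitaries, $\hat S$, and~$\hat R$.
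Replace $\hat S$ and $\hat R$ by the circuits $\hat S\otimes\hat S^{-1}$ and $\hat R\otimes\hat R^{-1}$ of~\ref{lem:swap}, whose second factors act on fresh oscillators in the state~$\vac$.
The claim follows with $G=S^{-1}\oplus R^{-1}$.
\end{proof}

\subsection{Disentangling the Gaussian by-product}

\begin{lemma}\label{lem:gauss}
For a Gaussian automaton~$G$ there are constants $C,c>0$ with the following property.
For each integer $r\ge1$, a circuit of spread at most $Cr^{\dd+1}$ maps $\hat G\,\vac$ to a state in which each oscillator is outside its vacuum with probability at most~$Ce^{-cr}$.
\end{lemma}

\begin{proof}
Let $g_K$ be the normalized wave function proportional to $e^{\pi\ii\,y\cdot Ky}$, where $K$ is complex symmetric with positive imaginary part.
A symplectic matrix with blocks $G_{ij}$ sends $g_K$ to $g_{K'}$, where $K'=(G_{21}+G_{22}K)(G_{11}+G_{12}K)^{-1}$.
Thus $\hat G\,\vac=g_K$ with $K=YX^{-1}$, where $X=G_{11}+\ii G_{12}$ and $Y=G_{21}+\ii G_{22}$.

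In momentum space $X$ and $Y$ are trigonometric polynomials, and preservation of~$\lambda$ gives $X^\dag Y-Y^\dag X=2\ii I$.
So $X$ is invertible at every real momentum.
Hence $K=V+\ii U$, where $V$ and $U=(XX^\dag)^{-1}$ are real symmetric convolution operators with real analytic symbols, and $U$ is strictly positive.
Choose a constant $u>0$ strictly below the spectrum of~$U$, and put
\begin{equation}
M_1=\big(u(U-u)\big)^{1/2},\qquad M_2=-(uU)^{-1}M_1 .
\end{equation}
These symbols are analytic as well.
So the kernels of $V$, $M_1$, and $M_2$ decay exponentially.

For real symmetric~$M$, multiplication by $e^{\pi\ii\,y\cdot My}$ is a {\bf shear} that sends $K$ to $K+M$.
Its conjugate by the on-site Fourier transform, with the appropriate sign, is a shear that sends $K^{-1}$ to $K^{-1}+M$.
Three shears give
\begin{equation}
\ii u\ \longmapsto\ M_1+\ii u\ \longmapsto\ \big((M_1+\ii u)^{-1}+M_2\big)^{-1}=\ii U\ \longmapsto\ V+\ii U ,
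\end{equation}
where we used $M_1^2+u^2=uU$.

Truncate the three kernels to range~$r$, and apply the inverses of the truncated shears to~$g_K$ in reverse order.
Each truncation changes an operator by $O(e^{-cr})$ in norm, uniformly in the torus.
The result is therefore $\hat G_r\,g_{\ii u}$ for a symplectic matrix with $\|G_r-I\|=O(e^{-cr})$.
Its second moments differ from those of the product state~$g_{\ii u}$ by $O(e^{-cr})$.
After the on-site rescaling that takes $g_{\ii u}$ to~$\vac$, every number operator has expectation $O(e^{-cr})$.
This bounds the probability of an excitation.

Finally, a truncated shear is a product of commuting gates, one on each ball~$B_r(x)$.
These fit in $(2r+1)^\dd$ layers, which gives the bound on the spread.
\end{proof}

\section{Rigidity of product states}\label{sec:rigid}

In this section the sites have arbitrary finite dimensions.
Fix a unit vector~$\ket0$ at each site~$x$, and let $n_x=I-\ket0\!\bra0$.
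All constants, including those implicit in~$O(\cdot)$, depend only on~$\dd$.

\begin{theorem}\label{thm:rigid}
There is $\epsilon_0=\epsilon_0(\dd)>0$ with the following property.
If $\varphi$ is a pure state of range~$1$ with $\varphi(n_x)\le\epsilon_0^2$ for all~$x$, then a locally generated automorphism maps $\varphi$ to the product state~$\ket0$.
\end{theorem}

The proof repeats the following step at growing length scales.

\begin{lemma}\label{lem:step}
Let $\varphi$ be a pure state of range~$1$ with $\varphi(n_x)\le\epsilon^2$ for all~$x$, where $3^\dd\epsilon^2\le\frac14$.
There is a circuit of $3^\dd$ layers, with gates $e^{k_x}$ where $k_x=-k_x^\dag$ is supported on~$B_1(x)$ and $\|k_x\|\le\epsilon$, that maps $\varphi$ to a state $\varphi'$ with $\varphi'(n_x)=O(\epsilon^4)$ for all~$x$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the cyclic vector of the irreducible representation defined by~$\varphi$.
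Order $\ZZ^\dd$ lexicographically, and define projectors
\begin{equation}
m_x=n_x\prod_{y\in B_1(x),\ y<x}(I-n_y).
\end{equation}
We first approximate $m_x\Omega$ by a small local creation operator acting on~$\Omega$.

Fix~$x$ and write $B=B_1(x)$.
The Hilbert space factors as $\mathcal H_B\otimes\mathcal H'$.
By irreducibility, the operators supported outside~$B$ are weakly dense among the bounded operators on~$\mathcal H'$.
Since $\varphi$ has range~$1$, it follows that
\begin{equation}
\braket{\Omega|n_x\,b|\Omega}=\varphi(n_x)\braket{\Omega|b|\Omega}
\qquad\text{for every bounded $b$ on }\mathcal H'.\label{eq:indep}\end{equation}
Let $\Omega_0=\braket{0_B|\Omega}\in\mathcal H'$, so that $\|\Omega-\ket{0_B}\otimes\Omega_0\|^2\le3^\dd\epsilon^2$.
Let $\pi$ be the projector of~$\mathcal H'$ onto~$\Omega_0$.
Then $\|(I-\pi)\Omega\|=O(\epsilon)$, and \eqref{eq:indep} gives
\begin{equation}
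\|m_x(I-\pi)\Omega\|\le\|n_x(I-\pi)\Omega\|=O(\epsilon^2).
\end{equation}
Write $m_x\pi\Omega=v_x\otimes\Omega_0/\|\Omega_0\|$ with $v_x\in\mathcal H_B$.
We have $\|v_x\|\le\epsilon$ and $n_xv_x=v_x$.
Put $c_x=\ket{v_x}\!\bra{0_B}$.
Since $c_x\Omega=\|\Omega_0\|\,m_x\pi\Omega$ and $c_x^\dag=c_x^\dag n_x$, we obtain
\begin{equation}
\|c_x\Omega-m_x\Omega\|=O(\epsilon^2),\qquad\|c_x^\dag\Omega\|\le\epsilon^2.\label{eq:creation}
\end{equation}

Set $k_x=c_x^\dag-c_x$, which has norm $\|v_x\|\le\epsilon$.
Arrange the gates $e^{k_x}$ in layers according to $x\bmod3$.
To compute $\varphi'(n_x)$, it suffices to keep the gates centered in a ball~$\Sigma$ around~$x$ whose radius depends only on~$\dd$.
Let $U$ be their ordered product.
Expanding to first order and using~\eqref{eq:creation},
\begin{equation}
n_xU\Omega=n_x\Big(I-\sum_{y\in\Sigma}m_y\Big)\Omega+O(\epsilon^2).\label{eq:firstorder}
\end{equation}
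If two sites $y,z$ are more than~$1$ apart, then $\|n_yn_z\Omega\|\le\epsilon^2$.
So the terms with $y\notin B_1(x)$ contribute $O(\epsilon^2)$.

There remains the operator $E=n_x(I-\sum_{y\in B_1(x)}m_y)$.
It is a function of the commuting projectors $n_z$ with $z\in B_2(x)$, and $\|E\|\le3^\dd$.
Consider a joint eigenspace in which $x$ is excited and the excited sites in~$B_2(x)$ are pairwise within distance~$1$.
There, exactly one $m_y$ with $y\in B_1(x)$ equals~$1$, namely the one for the first excited site, and so $E=0$.
Hence $E^2\le9^\dd\sum n_yn_z$, where the sum is over pairs in $B_2(x)$ that are more than~$1$ apart.
Thus $\|E\Omega\|=O(\epsilon^2)$, and $\varphi'(n_x)=\|n_xU\Omega\|^2=O(\epsilon^4)$.
\end{proof}

\begin{proof}[Proof of~\ref{thm:rigid}]
The circuit of~\ref{lem:step} has spread at most $2\cdot3^\dd$, so $\varphi'$ is pure and has range $b=1+4\cdot3^\dd$.
Block into cubes of side~$b$, with the product of the vectors~$\ket0$ as the new reference vector.
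The blocked state has range~$1$.
The projector~$n$ of a block is at most the sum of those of its sites.
So the blocked state satisfies the hypothesis of~\ref{lem:step} with $\epsilon$ replaced by $C\epsilon^2$, for a constant $C\ge1$.

Choose $\epsilon_0$ with $C\epsilon_0\le\frac12$ and $3^\dd\epsilon_0^2\le\frac14$, and iterate.
At stage $j=0,1,2,\ldots$, the generators have norm at most $\epsilon_j\le2^{-2^j}$ and diameter at most $3b^j$ in the original lattice.
Run the layers of stage~$j$ one after another during the interval $[1-2^{-j},1-2^{-j-1}]$, with continuous time profiles that vanish at their endpoints.
At each time of stage~$j$, the Hamiltonian has disjointly supported terms of norm $O(2^j\epsilon_j)$.
If $b^a<2$, then
\[
2^j\epsilon_j\,e^{(3b^j)^a}\longrightarrow0\qquad(j\to\infty),
\]
so \eqref{eq:decay} holds.
The evolution of a local operator is norm continuous on $[0,1]$, and after stage~$j$ each $n_x$ has expectation at most $\epsilon_{j+1}^2$.
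At $t=1$ all these expectations vanish, so the state is~$\ket0$.
\end{proof}

\section{Return to finite dimensions}\label{sec:finite}

Because $\epsilon_0$ does not depend on the site dimension, we can truncate infinite dimensional ancillas as finely as we like.

\begin{proposition}\label{prop:criterion}
Let $\psi$ be a translation invariant pure state of range $\ell\ge1$ with finite dimensional site space~$\mathcal H$.
Let $\kappa$ be a unit vector of a separable Hilbert space~$\mathcal K$.
Suppose that a periodic circuit of spread at most~$\rho$, with site space $\mathcal H\otimes\mathcal K$, maps the product state of $\ket0\otimes\kappa$ to a state that is at trace norm distance less than $\epsilon_0^2$ from $\Psi=\psi\otimes\kappa^{\otimes\ZZ^\dd}$ on every cube of side $\ell+4\rho$.
Then $\psi$ is trivial.
\end{proposition}

\begin{proof}
Choose increasing finite dimensional subspaces $\mathcal K_m\ni\kappa$ with dense union.
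For a gate~$U$, let $\Pi_m$ be the projector that replaces $\mathcal K$ by $\mathcal K_m$ on its support.
Take a polar decomposition $\Pi_mU\Pi_m=U_m|\Pi_mU\Pi_m|$, with $U_m$ unitary on the finite dimensional range of~$\Pi_m$.
As $m\to\infty$, the operators $\Pi_mU\Pi_m$ and $\Pi_mU^\dag\Pi_m$ converge strongly to $U$ and~$U^\dag$.
So $|\Pi_mU\Pi_m|\to I$, and hence $U_m\Pi_m\to U$, strongly.

Replace every gate $U$ by~$U_m$, periodically.
This does not increase the spread.
The output on a cube involves only finitely many gates, and there are finitely many cubes up to the period.
Thus, for large~$m$, the hypothesis holds for a circuit~$\gamma$ with the finite dimensional site space $\mathcal H\otimes\mathcal K_m$.

The state $\gamma_*^{-1}\Psi=\Psi\circ\gamma$ is pure and has range $\ell+2\rho$.
Block into cubes of that side, so that the range becomes~$1$.
Let $n$ be the projector on a block that is orthogonal to the product of the vectors $\ket0\otimes\kappa$.
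Then $\gamma(n)$ is supported on a cube of side $\ell+4\rho$, and it has expectation zero in the output of the circuit.
Therefore $\Psi(\gamma(n))<\epsilon_0^2$.
By~\ref{thm:rigid}, $\gamma_*^{-1}\Psi$ is trivial, and so is~$\psi$.
\end{proof}

\begin{proof}[Proof of~\ref{thm:states}]
Suppose that some refinement of the lattice of~$\psi$ has zero top Arf invariant.
Block and stabilize as in~\ref{prop:S}.
By~\ref{lem:state}, $\psi$ is pure and has some range $\ell\ge1$.

Follow the circuit of~\ref{prop:exact} by that of~\ref{lem:gauss} with parameter~$r$.
The spread of the composition is $\rho=O(r^{\dd+1})$.
Put $\kappa=f\otimes\vac$.
The output on a cube~$B$ of side $\ell+4\rho$ can be computed on a large torus, where $\psi_T$ agrees with~$\psi$ on~$B$.
It is the tensor product of $\psi|_B$, the vector $f^{\otimes B}$, and a state that lies outside the vacuum with probability $O(|B|e^{-cr})$.
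Its trace norm distance from $\psi|_B\otimes\kappa^{\otimes B}$ is therefore $O(|B|^{1/2}e^{-cr/2})$.
Since $|B|$ is polynomial in~$r$, this is less than $\epsilon_0^2$ for large~$r$.
By~\ref{prop:criterion}, $\psi$ is trivial.

By~\ref{lem:class}, this covers $\dd\neq0\bmod4$ and the case of odd qudit dimensions.
Now let $\dd=0\bmod4$, and let $\psi$ and $\psi'$ be nontrivial.
Every refinement of either lattice has top Arf invariant~$1$.
By additivity, $\psi\otimes\psi'$ and $\psi'\otimes\psi'$ are trivial.
Hence both $\psi$ and $\psi'$ are in the phase of $\psi\otimes\psi'\otimes\psi'$.
\end{proof}

\begin{lemma}\label{lem:clean}
Let $\alpha$ be any QCA and $o$ a pure product state.
Then $\alpha$ is generated with clean ancillas if and only if $\alpha_*o$ is trivial.
\end{lemma}

\begin{proof}
One direction is the case $\xi=o$ of~\eqref{eq:clean}.
Conversely, suppose that $\alpha_*o$ is trivial.
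By~\ref{lem:swap}, $\alpha_*o\otimes\alpha_*^{-1}o$ is trivial, and hence so is $\alpha^{-1}_*o$.
Choose ancillas in a pure product state~$o'$ and a locally generated~$\beta'$ with $\beta'_*(\alpha_*^{-1}o\otimes o')=o\otimes o'$.
Then
\[
\beta=(\mathrm{id}\otimes\beta')\circ(\alpha\otimes\alpha^{-1}\otimes\mathrm{id})
\]
is locally generated, and it maps $\xi\otimes o\otimes o'$ to $\alpha_*\xi\otimes o\otimes o'$ for every~$\xi$.
\end{proof}

\begin{proof}[Proof of~\ref{thm:main}]
The image of~$\ket0$ under~$\alpha$ is an invertible stabilizer state.
It is trivial by~\ref{thm:states}, unless the qudits are qubits and $\dd=0\bmod4$.
In that case $\mathfrak C(\dd,2)=0$ by~\cite[Thm.~1.1]{Haah}.
This means that $\alpha$, with ancillas, is a circuit composed with a shift, so the state is again trivial.
Now apply~\ref{lem:clean}.
\end{proof}

\begin{remark}
The circuit in~\ref{prop:exact} acts correctly only on narrow wave functions, and the circuit in~\ref{lem:gauss} disentangles only one Gaussian state.
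The gates $U_m$ of~\ref{prop:criterion} are uncontrolled on highly excited ancillas.
This is why our construction does not conflict with the invariants of~\cite{Yang,KLH}, which concern the action of a QCA on the whole operator algebra.
After composition with a locally generated automorphism, a stabilized Clifford QCA acts as the identity whenever its ancillas are clean.
Any obstruction to generating it by a Hamiltonian must therefore be found in its action on excited ancillas.
\end{remark}

\end{document}
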